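\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\qed}{\hfill\rule{7pt}{7pt}}
\newenvironment{proof}{\noindent{\bf Proof:}\hspace*{1em}}{\qed\bigskip}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1:}\hspace*{1em}}{\qed\bigskip}

\newcommand{\F}{\mathbb{F}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\calp}{\mathcal{P}}
\DeclareMathOperator*{\E}{\mathbb{E}}

\title{An Erd\H{o}s--Hajnal Theorem for Linear-Invariant Properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Erd\H{o}s and Hajnal conjectured that forbidding one induced subgraph raises the size of the largest homogeneous set from logarithmic to polynomial. We consider the corresponding problem for Boolean functions on $\F_2^n$. Every such function is constant on an affine subspace of dimension about $\log_2 n$, and for a random function this is best possible. We prove two theorems.
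\begin{enumerate}
\item A function that does not induce some fixed pattern on any linear subspace is constant on an affine subspace of dimension $n^{c}$, where $c>0$ depends only on the pattern. So every proper subspace-hereditary linear-invariant property has the Erd\H{o}s--Hajnal property. This was known in special cases, such as low-degree polynomials, sets of bounded VC-dimension and triangle-free sets.
\item Sets that meet every $m$-dimensional affine subspace jointly contain every fixed linear pattern, with density $2^{-\mathrm{poly}(m)}$, once $n \geq \mathrm{poly}(m)$.
\end{enumerate}
One step resembles the sub-coset selection method of Bhattacharyya, Grigorescu and Shapira. The proof uses the Kelley--Meka density increment and Mili\'cevi\'c's recent structure theorem for Freiman multi-homomorphisms.
\end{abstract}

\section{Introduction}\label{sec:intro}

A random Boolean function looks disordered in two ways. It is not constant on any large affine subspace, and every small function appears among its restrictions. This paper shows that the first kind of disorder forces the second, even when ``large'' means only a small power of the dimension. Put differently, a single forbidden restriction makes the dimension of the largest monochromatic affine subspace grow exponentially. This is the analogue for Boolean functions of the Erd\H{o}s--Hajnal conjecture for graphs.

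\subsection{Background on the Erd\H{o}s--Hajnal problem}

Every graph on $N$ vertices has a clique or an independent set of size $\Omega(\log N)$, and almost every graph has none of larger order. Erd\H{o}s and Hajnal \cite{EH89} conjectured that for every graph $H$ there is a $c>0$ such that every $N$-vertex graph with no induced copy of $H$ has a clique or an independent set of size $N^c$. They proved the bound $e^{c\sqrt{\log N}}$. See \cite{Chu14} for a survey.

For Boolean functions the starting point is very similar. Call an affine subspace of $\F_2^n$ a {\em flat}, and one of dimension $m$ an {\em $m$-flat}. Every $f:\F_2^n\to\zo$ is constant on a flat of dimension $\log_2 n-O(1)$ (see \cite{BQ00}). A union bound shows that a random $f$ is constant on no flat of dimension more than $(1+o(1))\log_2 n$. Functions that are constant on no $m$-flat are known as {\em affine dispersers} for dimension $m$.

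\subsection{Hereditary properties of Boolean functions}

Bhattacharyya, Grigorescu and Shapira \cite{BGS10} developed a correspondence between hereditary graph properties and {\em subspace-hereditary linear-invariant} properties of Boolean functions. These are the properties preserved by invertible linear changes of variables and by restriction to linear subspaces. Their work, continued in \cite{FTZ19,TZ19}, concerned testability. We need the following notion of an induced copy. For $\omega\in\F_2^s$ and $h=(h_1,\dots,h_s)\in(\F_2^n)^s$, write $\omega\cdot h=\sum_i\omega_ih_i$.

\begin{definition}[Induced pattern]
An {\em $s$-dimensional pattern} is a map $\sigma:\F_2^s\setminus\{0\}\to\zo$. A function $f:\F_2^n\to\zo$ {\em induces $\sigma$ at $h$} if $h_1,\dots,h_s$ are linearly independent and $f(\omega\cdot h)=\sigma(\omega)$ for all $\omega\neq 0$. If there is no such $h$, then $f$ is {\em $\sigma$-free}.
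\end{definition}

The origin is left out because it lies in every subspace, so a condition such as $f(0)=0$ says nothing about the rest of $f$. For the same reason, we call a subspace-hereditary linear-invariant property {\em proper} if, for each $b\in\zo$, some function with value $b$ at the origin fails to have it. Every member of a proper property is then $\sigma$-free for one of two fixed patterns $\sigma$. Examples include being a polynomial of degree at most $d$, and every nontrivial property that is closed under restriction to flats.

The Erd\H{o}s--Hajnal problem now asks whether a $\sigma$-free function must be constant on a flat of dimension $n^{\Omega(1)}$. We have not seen the question in print in this generality, but several special cases have been asked and answered, as we recall below.

\subsection{The main result}

The answer is positive for every pattern.

\begin{theorem}[Main Result]\label{thm:main}
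For every $s$ there is a $c>0$ such that the following holds for all $n\geq 2$. If $f:\F_2^n\to\zo$ is $\sigma$-free for some $s$-dimensional pattern $\sigma$, then $f$ is constant on a flat of dimension $\lfloor n^c\rfloor$.
\end{theorem}

Thus every proper subspace-hereditary linear-invariant property $\calp$ has a constant $c>0$ such that all its members are constant on flats of dimension $\lfloor n^c\rfloor$. Equivalently, affine dispersers for dimension $n^{o(1)}$ induce every fixed pattern when $n$ is large.

Here is how this relates to earlier work. Cohen and Tal \cite{CT15} showed that a polynomial of degree $d\geq2$ is constant on a flat of dimension $\Omega(n^{1/(d-1)})$. Alon, Fox and Zhao \cite{AFZ19} showed that a set of bounded VC-dimension is $\epsilon$-close to a union of cosets of a subspace of codimension $O(\log(1/\epsilon))$, which gives constant flats of dimension $\Omega(n)$. Nelson and Nomoto \cite{NN21} raised the quantitative question for triangle-free sets, that is, for the all-ones pattern with $s=2$. Hunter and Pohoata \cite{HP23} answered it with the bound $\Omega(n^{1/7})$. In their case the flat can even be taken to be a linear subspace (ignoring the origin), a refinement that we do not obtain in general.

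More general hereditary classes have structure theorems based on higher-order Fourier analysis \cite{TW21,TZ19}. These are designed for a fixed error $\epsilon$, whereas a constant $m$-flat calls for an error of about $2^{-m}$. For a general pattern we know of no previous bound of larger order than $\log n$.

A power of $n$ is the right form of the bound, and the exponent must tend to zero with $s$. This follows from a standard calculation (see \cite{CT15}), which we repeat in the appendix.

\begin{proposition}\label{prop:sharp}
For every $s\geq3$ there is an $s$-dimensional pattern $\sigma$ such that, for every $n$, some $\sigma$-free function on $\F_2^n$ is constant on no flat of dimension more than $O_s(n^{1/(s-2)})$.
\end{proposition}

\subsection{A counting lemma for blocking sets}

Our proof gives more than Theorem \ref{thm:main}. It does not need the two color classes to be complementary, and it finds many copies of the pattern.

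\begin{definition}[Blocking set]
A set $A\subseteq\F_2^n$ is {\em $m$-blocking} if it meets every $m$-flat.
\end{definition}

\begin{theorem}\label{thm:linear}
For every $s$ there is a $C=C_{\ref{thm:linear}}(s)$ such that the following holds for $m\geq2$ and $n\geq m^C$. Let $A_\omega\subseteq\F_2^n$, for $\omega\in\F_2^s\setminus\{0\}$, be $m$-blocking. Then at least a $2^{-m^C}$ fraction of all $h\in(\F_2^n)^s$ are linearly independent and satisfy $\omega\cdot h\in A_\omega$ for all $\omega\neq0$.
\end{theorem}

Theorem \ref{thm:linear} also covers colorings with more colors: a coloring that avoids a fixed pattern misses one of the pattern's colors on a flat of dimension $n^{\Omega(1)}$. Another consequence is the analogue of the counting form of the Erd\H{o}s--Hajnal conjecture (see \cite{BFP24} for graphs). Its proof is in the appendix.

\begin{corollary}\label{cor:viral}
For every $s$ there is a $C$ such that the following holds for $m\geq2$, $n\geq m^C$, every $f:\F_2^n\to\zo$ and every $s$-dimensional pattern $\sigma$. Either $f$ induces $\sigma$ at a fraction at least $2^{-m^C}$ of all $s$-tuples, or $f$ is constant on a fraction at least $2^{-m^C}$ of all $m$-flats.
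\end{corollary}

For comparison, a random function is constant on about a $2^{1-2^m}$ fraction of the $m$-flats.

\subsection{Paper overview}

Our plan has parallels with \cite{BGS10}, which builds on \cite{AFKS00,Gre05}. There, a pseudorandom coset containing plenty of both colors acts as a wildcard, and wildcards in the right linear position induce any pattern. To arrange this, one passes to sub-cosets that are selected by a linear rule, so that all linear dependencies survive. The precision demanded of the sub-cosets is chosen only after the order of the first partition is known.

These ingredients have loose analogues here, but regularity lemmas are far too costly for a polynomial bound. So we replace uniformity by a one-sided condition, thickness, much as the embedding argument of \cite{EH89} uses only lower bounds on densities. Section \ref{sec:thick} proves a counting lemma for two thick sets, using the method of Kelley and Meka \cite{KM23}. Section \ref{sec:select} shows how to select sub-cosets that refine the Fourier structure of many sets at once. Section \ref{sec:proof} alternates these two steps, once for each dimension of the pattern. Section \ref{sec:conclusion} lists open problems.

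The deepest result we use as a black box is Theorem \ref{thm:mil}, from a recent preprint of Mili\'cevi\'c \cite{Mil26}. It is not needed for $s\leq3$, and for $s=4$ its two-variable predecessor \cite{Mil24} suffices.

\section{One-Sided Pseudorandomness}\label{sec:thick}

Write $G=\F_2^n$, and identify sets with their indicator functions. The {\em density} of $A$ on a flat $Z$ is $\E_{x\in Z}A(x)$. We use
\[
f*g(h)=\E_{x}f(x)g(x+h),\qquad \widehat f(\xi)=\E_x f(x)(-1)^{\xi\cdot x}.
\]
The parameters $a,a',b,m,L,M,P,Q$ are always integers that are at least $2$. Constants $C$ are positive integers. Put $\lambda=129/128$.

\begin{definition}[Thick and spread sets]
A set $A\subseteq G$ is {\em $(L,k)$-thick} if it has density at least $2^{-L}$ on every flat of codimension at most $k$. A set of density $\alpha>0$ on a flat $Z$ is {\em $k$-spread in $Z$} if it has density less than $\lambda\alpha$ on every flat $Z'\subseteq Z$ of codimension at most $k$ in $Z$.
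\end{definition}

Two remarks will be used repeatedly. First, an $m$-blocking set has density at least $2^{-m}$ on every flat of dimension at least $m$, since such a flat can be partitioned into $m$-flats. Second, suppose $A$ has density at least $2^{-a}$ on $Z$. Passing to denser flats for as long as possible, and using $\lambda^{90}>2$, we find that
\begin{equation}\label{eq:increment}
\begin{array}{c}
\text{for every $k$ there is a flat $Z'\subseteq Z$, of codimension at most $90ak$ in $Z$,}\\
\text{on which $A$ has density at least $2^{-a}$ and in which $A$ is $k$-spread.}
\end{array}
\end{equation}

We use the Kelley--Meka density increment in the following form, which is implied by Lemma 3.1 of \cite{HP23}.

\begin{theorem}[Kelley--Meka \cite{KM23}, Bloom--Sisask \cite{BS23}]\label{thm:km}
There is an absolute constant $C_{\ref{thm:km}}$ with the following property. Suppose $A\subseteq G$ has density $\alpha\geq2^{-a}$, $S\subseteq G$ has density at least $2^{-b}$, and $|\alpha^{-2}\E_{h\in S}A*A(h)-1|>1/2$. Then $A$ has density at least $\lambda\alpha$ on a flat of codimension at most $C_{\ref{thm:km}}(ab)^4$.
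\end{theorem}

The two-set version below is also essentially due to Kelley and Meka. We derive it here because we need to know that the spreadness required of each set does not depend on the density of the other.

\begin{lemma}\label{lem:three}
There is an absolute constant $C=C_{\ref{lem:three}}$ with the following property. Let $A,B,S\subseteq G$ have densities $\alpha\geq2^{-a}$, $\beta\geq2^{-a'}$ and $\gamma\geq2^{-b}$. If $A$ is $(ab)^C$-spread and $B$ is $(a'b)^C$-spread in $G$, then
\[
\E_{x,y\in G}A(x)B(y)S(x+y)\geq\alpha\beta\gamma/4 .
\]
\end{lemma}

\begin{proof}
Let $p=4b$ and $b'=(a+1)p+1\leq7ab$. Put $f_A=A/\alpha-1$ and $g_A=f_A*f_A=\alpha^{-2}A*A-1$, so that $|g_A|\leq2^a$. Choose $C$ so that $(ab)^C\geq C_{\ref{thm:km}}(7a^2b)^4$ for all $a,b\geq2$. By Theorem \ref{thm:km} and the spreadness of $A$, each of the sets $\{g_A>1/2\}$ and $\{g_A<-1/2\}$ has density less than $2^{-b'}$. Hence
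\[
\E g_A^p\leq2^{-p}+2\cdot2^{-b'}2^{ap}=2^{1-p}.
\]
The same holds for the analogous function $g_B$. By the Cauchy--Schwarz inequality,
\[
\E(f_A*f_B)^p=\sum_{\xi_1+\dots+\xi_p=0}\ \prod_{i=1}^p\widehat{f_A}(\xi_i)\widehat{f_B}(\xi_i)\leq(\E g_A^p)^{1/2}(\E g_B^p)^{1/2}\leq2^{1-p}.
\]
As $p$ is even, H\"older's inequality gives
\[
\Big|\E_{h\in S}f_A*f_B(h)\Big|\leq(2^b\cdot2^{1-p})^{1/p}\leq 2^{3/8}/2<3/4 .
\]
Since $f_A*f_B=(\alpha\beta)^{-1}A*B-1$, the lemma follows.
\end{proof}

By translation, Lemma \ref{lem:three} applies equally to sets lying in three cosets $x+V$, $y+V$ and $x+y+V$ of a subspace $V$. This gives the main lemma of the section. The point to notice is that its lower bound does not depend on $P$.

\begin{lemma}[Counting lemma for thick sets]\label{lem:conv}
There is an absolute constant $C=C_{\ref{lem:conv}}$ with the following property. If $B,U\subseteq G$ are $(L,(LP)^C)$-thick, then $B*U(h)\geq2^{-L^C}$ for all but at most a $2^{-P}$ fraction of $h\in G$.
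\end{lemma}

\begin{proof}
Set
\[
k_B=L^{2C_{\ref{lem:three}}},\qquad k_T=(PL)^{C_{\ref{lem:three}}},\qquad r=90Lk_B,\qquad r_0=90P(r+k_T).
\]
Choose $C$ so that $r_0+r\leq(LP)^C$ and $2r+2L+2\leq L^C$ for all $L,P\geq2$. It suffices to show that every $T\subseteq G$ of density at least $2^{-P}$ contains an $h$ with $B*U(h)\geq2^{-L^C}$.

By \eqref{eq:increment}, there is a flat $t+V$ of codimension at most $r_0$ on which $T$ has density $\tau\geq2^{-P}$ and in which $T$ is $(r+k_T)$-spread. Now fix {\em any} coset $y+V$. We select three sub-cosets.
\begin{itemize}
\item By thickness, $B$ has density at least $2^{-L}$ on $y+V$. By \eqref{eq:increment}, there is a flat $y'+V'\subseteq y+V$, of codimension at most $r$ in $y+V$, on which $B$ has density at least $2^{-L}$ and in which $B$ is $k_B$-spread.
\item By averaging, $T$ has density at least $\tau$ on some coset $t'+V'\subseteq t+V$. It is $k_T$-spread there. Indeed, a flat of codimension at most $k_T$ in $t'+V'$ has codimension at most $r+k_T$ in $t+V$, so $T$ has density less than $\lambda\tau$ on it.
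\item The third coset, $y'+t'+V'$, is forced on us. By thickness, $U$ has density at least $2^{-L}$ on it.
\end{itemize}
Lemma \ref{lem:three} shows that the average of $B(z)T(h)U(z+h)$ over $z\in y'+V'$ and $h\in t'+V'$ is at least $2^{-2L-2}\tau$. So its average over $z\in y+V$ and $h\in t+V$ is at least $2^{-2r-2L-2}\tau$. This holds for every $y$, and averaging over $y$ gives
\[
\E_{h\in t+V}T(h)\,(B*U)(h)\geq2^{-L^C}\tau .
\]
Since $T$ has density $\tau$ on $t+V$, some $h\in T$ has $B*U(h)\geq2^{-L^C}$.
\end{proof}

\section{Selecting Sub-cosets}\label{sec:select}

Given sets $A_\omega\subseteq G$ for $\omega\in\zo^d$ and a tuple $h\in G^d$, write
\[
A[h]=\{x\in G:\ x+\omega\cdot h\in A_\omega\text{ for all }\omega\in\zo^d\}.
\]
A {\em box} is a set $h^0+W^d\subseteq G^d$, where $W\leq G$ is a subspace. The same $W$ is used in every coordinate. This matters because, for $x\in x_0+W$ and $h$ in the box, the point $x+\omega\cdot h$ stays in the coset $x_0+\omega\cdot h^0+W$. So a box and a point $x_0$ select $2^d$ cosets of $W$ that have the same linear dependencies as the vertices of a cube.

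The set $A[h]$ may have large Fourier coefficients, and they vary with $h$. The goal of this section is to find a box whose subspace $W$ is orthogonal to them for many $h$ in that same box. Following Gowers \cite{Gow01}, we first show that the frequencies depend on $h$ in a multi-affine way.

An {\em additive quadruple} is a solution of $t_1+t_2+t_3+t_4=0$ in $G$. A map $\varphi$ {\em respects} it if $\varphi$ is defined at all four points and $\sum_i\varphi(t_i)=0$. A map on $G^d$ is {\em multi-affine} if it is affine in each variable separately. Below, $H$ is an arbitrary finite-dimensional vector space over $\F_2$. We need two results from the literature. The first is the standard consequence of the Balog--Szemer\'edi--Gowers theorem and the polynomial Freiman--Ruzsa theorem, applied to the graph of $\varphi$.

\begin{theorem}[Gowers--Green--Manners--Tao \cite{GGMT25}]\label{thm:pfr}
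There is an absolute constant $C_{\ref{thm:pfr}}$ with the following property. If $S\subseteq G$ and $\varphi:S\to H$ respects at least a $\delta$ fraction of all additive quadruples in $G$, then $\varphi$ agrees with an affine map on a subset of $S$ of density at least $(\delta/2)^{C_{\ref{thm:pfr}}}$ in $G$.
\end{theorem}

The second is the quasipolynomial form of the structure theorem of Gowers and Mili\'cevi\'c \cite{GM20}.

\begin{theorem}[Mili\'cevi\'c \cite{Mil26}]\label{thm:mil}
For every $d\geq1$ there is a $C$ with the following property. Let $T\subseteq G^d$ have density at least $2^{-P}$, and let $\varphi:T\to H$ be a Freiman multi-homomorphism. That is, on each axis-parallel line, $\varphi$ respects all additive quadruples that lie in $T$. Then $\varphi$ agrees with a multi-affine map $G^d\to H$ on a subset of $T$ of density at least $2^{-P^C}$ in $G^d$.
\end{theorem}

We use only this structure theorem from \cite{Mil26}, and not the inverse theorem for the Gowers norms that is deduced from it there in high characteristic.

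\begin{lemma}\label{lem:freq}
For every $d\geq1$ there is a $C=C_{\ref{lem:freq}}(d)$ with the following property. Let $A_\omega\subseteq G$ be arbitrary sets, and let $T\subseteq G^d$ have density at least $2^{-Q}$. Suppose that for each $h\in T$ we are given $\xi(h)=(\xi_1(h),\dots,\xi_Q(h))\in G^Q$ with $|\widehat{A[h]}(\xi_j(h))|\geq2^{-Q}$ for all $j$. Then $\xi$ agrees with a multi-affine map $G^d\to G^Q$ on a subset of $T$ of density at least $2^{-Q^C}$ in $G^d$.
\end{lemma}

\begin{proof}
Fix a direction $i$ and a line in that direction, parametrized by $t=h_i$. Splitting the conditions according to the value of $\omega_i$, we have $A[h](x)=u(x)v(x+t)$ on this line, where $u,v:G\to\zo$ do not depend on $t$. For $x\in G^Q$ put $\mathbf u(x)=\prod_ju(x_j)$ and $\mathbf v(x)=\prod_jv(x_j)$. Write $\bar t=(t,\dots,t)\in G^Q$.

Let $S$ be any subset of the intersection of $T$ with the line, and let $\rho$ be its density in the line. Multiplying the $Q$ Fourier coefficients, we get for each $t\in S$ that
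\[
\Big|\E_{x\in G^Q}\mathbf u(x)\mathbf v(x+\bar t)(-1)^{\xi(t)\cdot x}\Big|\geq2^{-Q^2}.
\]
Let $e(t)$ be the sign of this average for $t\in S$, and let $e(t)=0$ for $t\notin S$. Average over $t$, and substitute $t=y+z$ and $x\mapsto x+\bar y$ with $y,z\in G$ uniform. This gives
\[
\rho2^{-Q^2}\leq\E_x\E_{y,z}\mathbf u(x+\bar y)\mathbf v(x+\bar z)K_x(y,z),
\qquad K_x(y,z)=e(y+z)(-1)^{\xi(y+z)\cdot(x+\bar y)},
\]
where $K_x(y,z)=0$ if $y+z\notin S$. Two applications of the Cauchy--Schwarz inequality remove $\mathbf u$ and $\mathbf v$:
\[
\rho^42^{-4Q^2}\leq\E_{y,y',z,z'}\E_xK_x(y,z)K_x(y,z')K_x(y',z)K_x(y',z').
\]
The points $y+z$, $y+z'$, $y'+z$, $y'+z'$ form a uniformly random additive quadruple. The inner average has absolute value at most $1$, and it vanishes unless $\xi|_S$ respects this quadruple. By Theorem \ref{thm:pfr}, $\xi$ agrees with an affine map on a subset of $S$ of density at least $(\rho^42^{-4Q^2-1})^{C_{\ref{thm:pfr}}}$ in the line.

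Now suppose $T'\subseteq T$ has density at least $2^{-R}$, where $R\geq Q^2$. At least a $2^{-R-1}$ fraction of the lines in direction $i$ meet $T'$ with density at least $2^{-R-1}$. Apply the previous paragraph to each of these lines, and discard the other lines. We obtain a subset of $T'$ of density $2^{-O(R)}$ on which $\xi$ agrees with an affine map along every line in direction $i$. This property is inherited by subsets. So, treating $i=1,\dots,d$ in turn, we reach a subset of $T$ of density $2^{-O_d(Q^2)}$ on which $\xi$ is a Freiman multi-homomorphism. Theorem \ref{thm:mil} finishes the proof.
\end{proof}

Next we make multi-affine frequencies orthogonal to a box. This is where the dimension drops to a power of $n$, as it does for low-degree polynomials in \cite{CT15}. We use the Chevalley--Warning theorem: polynomials over $\F_2$ without constant terms have a common nonzero root if the number of variables exceeds the sum of their degrees.

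\begin{lemma}\label{lem:box}
For every $d\geq1$ there is a $C=C_{\ref{lem:box}}(d)$ such that the following holds when $n\geq(QM)^C$. Let $\Lambda_1,\dots,\Lambda_Q:G^d\to G$ be multi-affine, and let $T\subseteq G^d$. Then there is a box $h^0+W^d$ with $\dim W=M$ on which $T$ is at least as dense as in $G^d$, and such that $\Lambda_j(h)\cdot w=0$ for all $j$, all $h$ in the box and all $w\in W$.
\end{lemma}

\begin{proof}
Put $D=d+1$, and define $R_j:G^D\to\F_2$ by $R_j(z)=\Lambda_j(z_1,\dots,z_d)\cdot z_D$. On any box $z^0+V^D$ we can write $R_j(z^0+v)=\sum_{I\subseteq[D]}R_{j,I}((v_i)_{i\in I})$, where each $R_{j,I}$ is multilinear. The {\em degree} of $R_j$ on the box is the largest $|I|$ with $R_{j,I}\neq0$, and constants have degree $0$. Define
\[
M_0=M,\qquad M_e=Q2^DD\,M_{e-1}^D+M_{e-1}+1\quad(1\leq e\leq D),
\]
and choose $C$ so that $M_D\leq(QM)^C$.

Suppose that $e\geq1$, that $\dim V\geq M_e$, and that every $R_j$ has degree at most $e$ on $z^0+V^D$. We claim that there is a $W\leq V$ of dimension $M_{e-1}$ such that $R_{j,I}$ vanishes on $W^I$ whenever $|I|=e$. Choose a basis of $W$ one vector at a time. Given $w_1,\dots,w_k$ with $k<M_{e-1}$, we seek a nonzero $w$ in a complement of their span in $V$. We require each of these forms to vanish on every $e$-tuple from $\{w_1,\dots,w_k,w\}$ that involves $w$. There are at most $Q2^DM_{e-1}^D$ such equations. Each is a polynomial in $w$ of degree at most $D$ with no constant term. The complement has dimension at least $M_e-M_{e-1}$, which exceeds the sum of the degrees, so $w$ exists. The claim follows by multilinearity.

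The box $z^0+V^D$ is partitioned into cosets of $W^D$, and on each of them every $R_j$ has degree at most $e-1$. Pass to a coset on which $T\times G$ is at least as dense as on $z^0+V^D$.

Starting from $G^D$ and doing this for $e=D,\dots,1$, we reach a box $(h^0+W^d)\times(y^0+W)$ with $\dim W=M$ on which all the $R_j$ are constant. For $h\in h^0+W^d$ and $w\in W$, we then have $\Lambda_j(h)\cdot w=R_j(h,y^0+w)+R_j(h,y^0)=0$.
\end{proof}

Applying Lemma \ref{lem:box} to the set and the multi-affine map produced by Lemma \ref{lem:freq} gives the selection statement that we need. The fraction in its conclusion does not depend on $M$.

\begin{corollary}[Sub-coset selection]\label{cor:select}
For every $d\geq1$ there is a $C=C_{\ref{cor:select}}(d)$ such that the following holds when $n\geq(QM)^C$. Let $T$ and $\xi$ be as in Lemma \ref{lem:freq}. Then there is a box $h^0+W^d$ with $\dim W=M$ in which at least a $2^{-Q^C}$ fraction of the points $h$ belong to $T$ and have all of $\xi_1(h),\dots,\xi_Q(h)$ orthogonal to $W$.
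\end{corollary}

\section{Inducing Every Pattern}\label{sec:proof}

Our theorems follow from the next statement, which says that blocking sets contain a cube in almost every direction.

\begin{theorem}\label{thm:cube}
For every $d\geq0$ there is a $C=C_{\ref{thm:cube}}(d)$ such that the following holds when $n\geq(mP)^C$. If the sets $A_\omega\subseteq G$, for $\omega\in\zo^d$, are $m$-blocking, then $A[h]$ has density at least $2^{-m^C}$ for all but at most a $2^{-P}$ fraction of $h\in G^d$.
\end{theorem}

We first deduce the results of the introduction.

\bigskip

\begin{proofof}{Theorem \ref{thm:linear}}
We show by induction on $s$ that there is a $B_s$ such that, for $n\geq m^{B_s}$, at least a $2^{-m^{B_s}}$ fraction of $h\in G^s$ satisfy $\omega\cdot h\in A_\omega$ for all $\omega\neq0$. The case $s=0$ is trivial, with $B_0=1$.

For $s\geq1$, write $h=(x,h')$ with $h'\in G^{s-1}$, and put $P=m^{B_{s-1}}+1$. The conditions with $\omega_1=0$ involve only $h'$. By induction, they hold for at least a $2^{1-P}$ fraction of $h'$. The conditions with $\omega_1=1$ say that $x+\omega'\cdot h'\in A_{(1,\omega')}$ for all $\omega'\in\zo^{s-1}$. Let $C=C_{\ref{thm:cube}}(s-1)$. By Theorem \ref{thm:cube}, if $n\geq(mP)^C$, then outside a $2^{-P}$ fraction of $h'$ these conditions hold for at least a $2^{-m^C}$ fraction of $x$. So at least a $2^{-P-m^C}$ fraction of $h$ satisfy all the conditions, which completes the induction.

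At most a $2^{s-n}$ fraction of the tuples are linearly dependent. Enlarging the constant therefore gives the theorem.
\end{proofof}

\begin{proofof}{Theorem \ref{thm:main}}
Let $c=1/C_{\ref{thm:linear}}(s)$ and $m=\lfloor n^c\rfloor$. If $m=1$, any two points with the same value form the required flat. Otherwise, suppose that $f$ is constant on no $m$-flat. Then $f^{-1}(0)$ and $f^{-1}(1)$ are both $m$-blocking. Theorem \ref{thm:linear}, applied with $A_\omega=f^{-1}(\sigma(\omega))$, shows that $f$ induces $\sigma$. This is a contradiction.
\end{proofof}

\subsection{Proof of Theorem \ref{thm:cube}}

We begin with an outline. A $(d+1)$-dimensional cube is a pair of parallel $d$-dimensional faces. So the number of cubes in a given direction is a convolution of two sets of the form $A[h]$, and Lemma \ref{lem:conv} bounds it from below if both sets are thick. The induction hypothesis, however, says only that they are dense.

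To get from dense to thick, suppose that for many $h$ the set $A[h]$ is sparse on some flat of small codimension. These flats depend on $h$, but Corollary \ref{cor:select} lets us replace them by a single coset $x_0+W$, for many $h$ in a box with the same $W$. Blocking sets remain blocking on the selected cosets, so we can apply the induction hypothesis there and reach a contradiction.

The price is that ``many'' is now a much smaller fraction than before. This is harmless, because the density bound in Theorem \ref{thm:cube} does not depend on $P$. We may therefore fix the precision of the second application after the order of the partitions is known. This plays the role that the functional regularity lemma plays in \cite{BGS10}.

\begin{lemma}[From dense to thick]\label{lem:thick}
Suppose Theorem \ref{thm:cube} holds for $d$ with constant $C$, and put $L=m^C$. Then there is a $C'=C'(d)$ such that the following holds when $n\geq(mP)^{C'}$. If the sets $A_\omega$, for $\omega\in\zo^d$, are $m$-blocking, then $A[h]$ is $(L+2,P)$-thick for all but at most a $2^{-P}$ fraction of $h\in G^d$.
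\end{lemma}

\begin{proof}
If $d=0$ we take $C'=2$. Then every flat of codimension at most $P$ has dimension at least $m$, and the one set in question has density at least $2^{-m}$ on it. So assume $d\geq1$. Define, in this order,
\[
Q=P+L+2,\qquad P'=Q^{C_{\ref{cor:select}}(d)}+P+2,\qquad M=(mP')^C .
\]
Each of these is at most $(mP)^{O_d(1)}$. Choose $C'$ so that $(mP)^{C'}$ is at least both $(m(P+1))^C$ and $(QM)^{C_{\ref{cor:select}}(d)}$.

Suppose the conclusion fails. By Theorem \ref{thm:cube} with $P+1$ in place of $P$, there is a set $T\subseteq G^d$ of density at least $2^{-P-1}\geq2^{-Q}$ with the following two properties. For each $h\in T$, the set $A[h]$ has density at least $2^{-L}$ in $G$. For each $h\in T$, it has density less than $2^{-L-2}$ on some flat $z_h+V_h$ of codimension at most $P$.

\medskip\noindent{\em Step 1: discarding small frequencies.}
For $h\in T$, let $\Gamma_h$ be the span of those $\xi\in V_h^\perp$ with $|\widehat{A[h]}(\xi)|\geq2^{-Q}$, and let $Z_h=z_h+\Gamma_h^\perp$. For any subspace $\Gamma$, the density of $A[h]$ on $z_h+\Gamma^\perp$ equals
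\[
\sum_{\xi\in\Gamma}\widehat{A[h]}(\xi)(-1)^{\xi\cdot z_h}.
\]
So the densities on $Z_h$ and on $z_h+V_h$ differ by at most $2^P2^{-Q}=2^{-L-2}$. Hence $A[h]$ has density less than $2^{-L-1}$ on $Z_h$, a flat of codimension at most $P$.

Choose a basis of $\Gamma_h$ from among the frequencies that span it, and pad it with zeros to a list $\xi_1(h),\dots,\xi_Q(h)$. Since $\widehat{A[h]}(0)\geq2^{-L}$, every entry of the list satisfies $|\widehat{A[h]}(\xi_j(h))|\geq2^{-Q}$.

\medskip\noindent{\em Step 2: selecting the sub-cosets.}
Corollary \ref{cor:select} gives a box $h^0+W^d$ with $\dim W=M$, and a subset $T'$ of the box. It has relative density at least $2^{-Q^{C_{\ref{cor:select}}(d)}}$, it is contained in $T$, and $W\leq\Gamma_h^\perp$ for all $h\in T'$.

For $h\in T'$, the flat $Z_h$ is a union of cosets of $W$. By Markov's inequality, $A[h]$ has density less than $2^{-L}$ on at least half of them. These cosets make up at least a $2^{-P-1}$ fraction of $G$. Averaging over $h\in T'$, we find a single $x_0\in G$ such that
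\begin{equation}\label{eq:bad}
\text{$A[h]$ has density less than $2^{-L}$ on $x_0+W$ for at least a $2^{1-P'}$ fraction of $h\in h^0+W^d$.}
\end{equation}

\medskip\noindent{\em Step 3: counting on the sub-cosets.}
For $\omega\in\zo^d$, define
\[
A'_\omega=\{w\in W:\ x_0+\omega\cdot h^0+w\in A_\omega\}.
\]
These sets are $m$-blocking in $W\cong\F_2^M$, because a translate of an $m$-flat is an $m$-flat. For $g\in W^d$ and $w\in W$, we have $w\in A'[g]$ if and only if $x_0+w\in A[h^0+g]$. Since $M=(mP')^C$, Theorem \ref{thm:cube} applies in $W$ with parameter $P'$. It shows that $A'[g]$ has density less than $2^{-L}$ for at most a $2^{-P'}$ fraction of $g\in W^d$. This contradicts \eqref{eq:bad}.
\end{proof}

\begin{proofof}{Theorem \ref{thm:cube}}
We use induction on $d$. For $d=0$ we may take $C=1$, since an $m$-blocking set has density at least $2^{-m}$.

Assume the theorem for $d$, and let $L$ and $C'$ be as in Lemma \ref{lem:thick}. Put
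\[
L_1=L+2,\qquad P_1=(L_1(P+1))^{C_{\ref{lem:conv}}},
\]
so that $P_1\geq P+2$. Suppose $n\geq(mP_1)^{C'}$.

Let $A_\omega$, for $\omega\in\zo^{d+1}$, be $m$-blocking. For $h\in G^d$, let $B[h]$ and $U[h]$ be the sets formed from the two families $(A_{(\omega',0)})_{\omega'\in\zo^d}$ and $(A_{(\omega',1)})_{\omega'\in\zo^d}$. For $t\in G$ we have $A[(h,t)](x)=B[h](x)\,U[h](x+t)$. So the density of $A[(h,t)]$ is $B[h]*U[h](t)$.

By Lemma \ref{lem:thick}, both $B[h]$ and $U[h]$ are $(L_1,P_1)$-thick for all but a $2\cdot2^{-P_1}\leq2^{-P-1}$ fraction of $h$. For each such $h$, Lemma \ref{lem:conv} with parameters $L_1$ and $P+1$ shows that
\[
B[h]*U[h](t)\geq2^{-L_1^{C_{\ref{lem:conv}}}}
\]
for all but a $2^{-P-1}$ fraction of $t$. In total, at most a $2^{-P}$ fraction of the pairs $(h,t)$ are exceptional.

Finally, $L_1^{C_{\ref{lem:conv}}}\leq m^{O_d(1)}$ regardless of $P$, and $(mP_1)^{C'}\leq(mP)^{O_d(1)}$. This proves the theorem for $d+1$.
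\end{proofof}

\section{Concluding Remarks and Open Problems}\label{sec:conclusion}

The flat in Theorem \ref{thm:main} need not pass through the origin. The main question that we leave open is whether a $\sigma$-free function must be constant on the nonzero points of a {\em linear} subspace of dimension $n^{\Omega(1)}$. This would be an Erd\H{o}s--Hajnal theorem for binary matroids, with projective rather than affine geometries as the homogeneous objects. The usual way to build such a subspace is to find a constant flat $x+W$ and recurse inside $W$, as in the Ramsey theorem of \cite{BGS10}. With Theorem \ref{thm:main}, each round replaces $n$ by $n^c$, which loses far too much. One would need a version of our argument in which the losses in successive rounds add up instead of compounding.

Here are some further problems.

\begin{itemize}
\item The exponent in Theorem \ref{thm:main} depends on the constants in Theorem \ref{thm:mil}, and we have not tried to estimate it. Proposition \ref{prop:sharp} shows that it is $O(1/s)$. Are low-degree polynomials close to extremal, in the sense that one can take $c=1/\mathrm{poly}(s)$?

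\item Our induction uses the fact that a flat over $\F_2$ is a union of just two parallel hyperplanes, so that each step is a convolution. Over $\F_p$ with $p$ odd, each step would have to count $p$-term progressions with a prescribed common difference. We do not know whether Theorem \ref{thm:cube} extends to that setting.

\item Lemma \ref{lem:freq} finds a multi-affine map on all of $G^d$, but we only use its restriction to one box. A direct proof of Corollary \ref{cor:select}, avoiding Theorem \ref{thm:mil}, would make the argument more elementary and might give a much better exponent.
\end{itemize}

\appendix

\section{Deferred proofs from Section \ref{sec:intro}}

\begin{proofof}{Proposition \ref{prop:sharp}}
Let $\sigma$ take the value $1$ exactly once. A polynomial of degree at most $s-1$ that vanishes at the origin sums to zero over the nonzero points of every $s$-dimensional subspace. It is therefore $\sigma$-free.

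Let $g$ be a uniformly random polynomial of degree at most $s-1$ on $\F_2^n$. Its restriction to a given $m$-flat is a uniformly random polynomial of degree at most $s-1$ in $m$ variables. So it is constant with probability at most $2^{-\binom m{s-1}}$. There are at most $2^{(m+1)n}$ flats of dimension $m$. Hence some $g$ is constant on none of them once $\binom m{s-1}>(m+1)n$, and this holds for some $m=O_s(n^{1/(s-2)})$. Take $f=g+g(0)$.
\end{proofof}

\begin{proofof}{Corollary \ref{cor:viral}}
Put $M=(m+1)^{C_{\ref{thm:linear}}(s)}$, and take $C$ large enough that $n>\max(M,s)$. By Theorem \ref{thm:linear}, every $M$-dimensional subspace contains either a tuple at which $f$ induces $\sigma$, or an $(m+1)$-flat on which $f$ is constant. In the second case it contains a constant $m$-flat that avoids the origin. One of the two alternatives holds for at least half of the $M$-dimensional subspaces.

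Such a subspace contains at most $2^{sM}$ tuples and at most $2^{(m+1)M}$ flats of dimension $m$. The group $\mathrm{GL}_n(\F_2)$ acts transitively on independent $s$-tuples, and also on $m$-flats that avoid the origin. By double counting, either $f$ induces $\sigma$ at a fraction at least $2^{-sM-1}$ of the independent tuples, or $f$ is constant on a fraction at least $2^{-(m+1)M-1}$ of the $m$-flats that avoid the origin. These two families make up at least half of all $s$-tuples and half of all $m$-flats, respectively. Since $M\leq m^{O_s(1)}$, the corollary follows.
\end{proofof}

\end{document}
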